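\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Gr}{\mathrm{Gr}}

\title[The Franchetta conjecture in absolute Hodge cohomology]{The generalized Franchetta conjecture in absolute Hodge cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the generalized Franchetta conjecture holds in the absolute Hodge cohomology $H^*(-,\Omega^*_{-/\QQ})$, in every codimension, for all powers and Hilbert schemes of $K3$ surfaces of every genus. The same holds for the powers of any polarized hyper-K\"ahler variety with $b_2\geq 6$. We deduce Beauville's splitting principle and the Beauville--Voisin conjecture in this cohomology theory. The conjectures modulo rational equivalence are not settled.
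\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\noindent Varieties are complex unless stated otherwise, and Chow groups have rational coefficients. Let $X$ be a polarized $K3$ surface of genus $g$. A cycle on $X^n$ or on the Hilbert scheme $X^{[n]}$ is called \emph{generically defined} if it is the restriction of a cycle on the corresponding family over the moduli stack $\mathcal{F}_g$. O'Grady \cite{OG} asked whether all generically defined zero-cycles on $X$ are proportional to the canonical class of Beauville and Voisin \cite{BV}. Following Fu, Laterveer and Vial \cite{FLV}, the problem is now posed for all powers (see \cite[Conjecture 4.1]{MSY}) and for polarized hyper-K\"ahler varieties.

\begin{question}[Generalized Franchetta conjecture]\label{Q}
Does a generically defined cycle vanish as soon as its cohomology class does?
\end{question}

For the surface itself, Pavic, Shen and Yin \cite{PSY} settled the genera $g\leq 10$ and $g=12,13,16,18,20$. The genera $11,14,15,21,22$ were added in \cite{Lu1,FL,Qui,Me,Lu2}. In all of these cases the universal surface is rationally connected, which fails for large $g$. Two results apply to every genus. Beauville \cite{Be2} proved the conjecture along a hypersurface of $\mathcal{F}_g$. Bergeron and Li \cite{BL} proved it in the cohomology of the universal surface over a dense open set. Their method extends to hyper-K\"ahler varieties, for cycles whose codimension is small compared to $b_2$.

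Here we treat all genera, powers and codimensions, at the cost of replacing Chow groups by their infinitesimal counterpart. For a smooth projective variety $Z$ put
\[
A^{p,q}(Z)=H^q(Z,\Omega^p_{Z/\QQ}),
\]
and let $c:\CH^p(Z)\to A^{p,p}(Z)$ be the cycle class map \cite{Sr,EP}. Since the differentials are taken over $\QQ$, the map $c$ retains the invariants of Mumford and Griffiths of a homologically trivial cycle. For example, it detects the infinite-dimensionality of $\CH_0$ of a $K3$ surface.

\begin{thm}\label{K3}
Let $X$ be a polarized $K3$ surface of any genus $g\geq2$, and let $n\geq1$. Every homologically trivial, generically defined cycle $z$ on $X^n$ or on $X^{[n]}$ satisfies $c(z)=0$.
\end{thm}

The analogous statement for curves is false: Green and Griffiths \cite{GG1} showed that the Faber--Pandharipande cycle on the square of a generic curve of genus at least $4$ has a nonzero infinitesimal invariant.

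The ring $A(Z)$ carries a natural filtration $L^\bullet$, recalled in Section 1, which plays the role of the Bloch--Beilinson filtration. Beauville \cite{Be1} predicted that the latter splits multiplicatively on hyper-K\"ahler varieties. We prove this for $L^\bullet$, with no assumption on the deformation type other than a bound on $b_2$ satisfied by all known examples.

\begin{thm}\label{HK}
Let $X$ be a polarized hyper-K\"ahler variety with $b_2(X)\geq6$, and let $n\geq1$. There are decompositions
\[
A^{p,q}(X^n)=\bigoplus_{i\geq0}A^{p,q}_{(i)}
\]
with the following properties:
\begin{enumerate}
\item[(i)] $L^iA^{p,q}(X^n)=\bigoplus_{i'\geq i}A^{p,q}_{(i')}$;
\item[(ii)] $A^{p,q}_{(i)}\cdot A^{p',q'}_{(i')}\subset A^{p+p',q+q'}_{(i+i')}$;
\item[(iii)] $c(z)\in A^{p,p}_{(0)}$ if $z\in\CH^p(X^n)$ is generically defined or is a divisor.
\end{enumerate}
In particular, if a polynomial $z$ in divisors and generically defined cycles is homologically trivial, then $c(z)=0$.
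\end{thm}

Chern classes and diagonals are generically defined. Hence the last assertion contains the Beauville--Voisin conjecture and Voisin's extension of it to powers \cite{Vo}, after applying $c$. For $K3$ surfaces this includes Kimura's finiteness relation (see \cite{Yin}).

These results fall short of Question \ref{Q}. The map $c$ is not injective in general, and we obtain no new genus modulo rational equivalence.

Section 1 introduces the families to which the argument applies. Section 2 proves a vanishing theorem for them: a nonzero infinitesimal invariant would give a vector-valued modular form for $\mathrm{O}(2,m)$, and then a Hilbert modular form with a negative weight. Theorem \ref{K3} is deduced in Section 3, and Theorem \ref{HK} in Section 4.

The use of arithmetic groups for Question \ref{Q} is due to Bergeron and Li; for abelian varieties see Fakhruddin \cite{Fa}. Bergeron and Li need the relevant Hodge classes to be spanned by special cycles, which restricts the codimension. We need only their images in certain coherent sheaves, and no restriction arises. Lemma \ref{Hilb} is close to the vanishing theorems of Ma \cite{Ma}, who proves a stronger bound when the Witt index is $2$.

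\section{Absolute Hodge cohomology and the basic setting}

\noindent Let $Z$ be smooth and projective, and put $k=\overline{\QQ}$. Differentials over $k$ and over $\QQ$ agree. The group $A^{p,q}(Z)$ is the direct limit of the groups $H^q(Z_T,\Omega^p_{Z_T/k})$, where $Z_T\to T$ runs over the models of $Z$ over smooth affine $k$-varieties. Thus $A$ has products, pullbacks, pushforwards and cycle classes with the usual compatibilities \cite{Sr}.

Let $L^iA^{p,q}(Z)$ be the image of $H^q(Z,\Omega^i_{\CC/k}\wedge\Omega^{p-i}_{Z/k})$. This is a finite filtration, and $L^1$ is the kernel of the natural map
\[
A^{p,q}(Z)\to H^{p,q}(Z),\qquad a\mapsto\bar a.
\]
More generally,
\begin{equation}\label{graded}
\Gr^i_LA^{p,q}(Z)\ \text{ is a subquotient of }\ \Omega^i_{\CC/k}\otimes_\CC H^{p-i,q}(Z).
\end{equation}
Products, pullbacks and the trace maps of projections are filtered at the level of complexes. Therefore a correspondence $\Pi\in A^{d,d}(Z\times Z)$, where $d=\dim Z$, preserves $L^\bullet$ and acts on \eqref{graded} through $\mathrm{id}\otimes\overline\Pi$.

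For a smooth quasi-projective variety $Y$ with smooth projective compactification $\overline Y$, set
\[
P^{p,q}(Y)=\mathrm{Im}\bigl(H^q(\overline Y,\Omega^p_{\overline Y})\to H^q(Y,\Omega^p_Y)\bigr).
\]
Here the differentials are over $\CC$. We call the elements of $P^{p,q}(Y)$ \emph{pure classes}. They do not depend on $\overline Y$, they include cycle classes, and they are stable under products, pullbacks and proper pushforwards.

Next let $V$ be a rational quadratic space of signature $(2,m)$ with $m\geq3$. Let $D$ be a component of its period domain, let $G=\mathrm{Spin}(V)$, and let $\Gamma\subset G(\QQ)$ be a neat arithmetic subgroup. Then $S=\Gamma\backslash D$ is smooth and quasi-projective. For $t\in D$, let $h_t\in\mathfrak{so}(V_\CC)$ be the element acting by $1,0,-1$ on $V^{2,0}_t,V^{1,1}_t,V^{0,2}_t$. A polarizable rational variation of Hodge structure on $S$ is called \emph{homogeneous} if its local system comes from an algebraic representation $H$ of $G$, and $h_t$ acts on $H^{a,b}_t$ by $(a-b)/2$.

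Let $\pi:Y\to B$ be a smooth projective morphism, with $B$ smooth, connected and quasi-projective. We say that $\pi$ is \emph{of orthogonal type} if there is a morphism $\varphi:B\to S$, with $S$ as above, with the following property. For each $w$ there are a homogeneous variation $\VV^w$ of weight $w$ and a morphism of variations $\varphi^*\VV^w\to R^w\pi_*\QQ$ such that
\begin{equation}\label{star}
W_{j+w}H^j(S,\VV^w)\to W_{j+w}H^j(B,R^w\pi_*\QQ)\ \text{ is surjective for all }j.
\end{equation}
Note that $j+w$ is the lowest possible weight on both sides.

Both theorems rest on the following statement.

\begin{prop}\label{Key}
Assume that $\pi:Y\to B$ becomes of orthogonal type on a finite \'etale cover of $B$. Let $a\in P^{p,q}(Y)$. Suppose that $q>p$, or that $q=p$ and $a$ restricts to zero on one fiber. Then $a$ vanishes on $\pi^{-1}(U)$ for every affine open $U\subset B$.
\end{prop}

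Two remarks explain the scope of the results.
\begin{enumerate}
\item[(i)] The formal tangent space to $\CH^p(Z)$ is $A^{p-1,p}(Z)$, and cycles act on it through $c$; see \cite{GG2}. So the cycles $z$ in Theorems \ref{K3} and \ref{HK} act as zero on the tangent spaces to all Chow groups, both by multiplication and as correspondences.
\item[(ii)] For zero-cycles on the $K3$ surface itself, Theorem \ref{K3} is elementary. Its content lies in the higher powers. The sheaves which receive the invariants in the case $q=p$ are nonzero already for cycles of codimension $4$ on $X^3$, and a global argument is needed to show that they have no sections.
\end{enumerate}

\section{Infinitesimal invariants as modular forms}

\noindent This section proves Proposition \ref{Key}. Fix $t\in D$. The centralizer of $h_t$ in $\mathfrak{so}(V_\CC)$ is $\mathfrak l=\CC h_t\oplus\mathfrak{so}(m)$. An irreducible representation of the stabilizer of $t$ in $G(\RR)$ is given by a pair $(\kappa,\mu)$. Here $\kappa$ is the eigenvalue of $h_t$, and $\mu=(\mu_1,\mu_2,\dots)$ is a dominant weight of $\mathfrak{so}(m)$. We write $\mathcal E_{\kappa,\mu}$ for the associated homogeneous holomorphic vector bundle on $D$. The Hodge line bundle has $\kappa=1$ and $\mu=0$, while $\Omega^1_D$ has $\kappa=1$ and $\mu=(1,0,\dots,0)$.

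\begin{lem}\label{Hilb}
If $\mu_1>\max(\kappa,0)$, then every $\Gamma$-invariant holomorphic section of $\mathcal E_{\kappa,\mu}$ is zero.
\end{lem}

\begin{proof}
We first recall that a Hilbert modular form $f$ over a real quadratic field, of weight $(k_1,k_2)$ with $k_1\neq k_2$ and $k_2<0$, is zero. Since the weights differ, $f$ is a cusp form, so $|f|y_1^{k_1/2}y_2^{k_2/2}$ is bounded (see \cite[Chapter I]{Fr}). Its Fourier coefficients therefore satisfy
\[
|a_\nu|\leq C\,y_1^{-k_1/2}y_2^{-k_2/2}e^{2\pi(\nu_1y_1+\nu_2y_2)}
\]
for all $y_1,y_2>0$. Letting $y_2\to0$ gives $a_\nu=0$.

By Meyer's theorem, $V$ is the orthogonal sum of a hyperbolic plane and a space $V'$ of signature $(1,m-1)$. Choose $v\in V'$ with $v^2>0$. The complement of $v$ in $V'$ is negative definite of rank at least $2$, so it represents more than one square class. Hence it contains a vector $v'\neq0$ such that $-v^2v'^2$ is not a square. Let $W$ be spanned by the hyperbolic plane, $v$ and $v'$. Then $W$ has signature $(2,2)$ and
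\[
\mathrm{Spin}(W)=\mathrm{Res}_{F/\QQ}\mathrm{SL}_2,\qquad F=\QQ\bigl(\sqrt{-v^2v'^2}\bigr).
\]
The subdomain $D_W\subset D$ is a product of two upper half planes.

For $t\in D_W$, let $N\subset W_\RR$ be the negative plane orthogonal to $V^{2,0}_t$. Let $h_N\in\mathfrak{so}(N_\CC)$ have eigenvalues $\pm1$ on $N_\CC$. The standard Cartan elements of the two factors $\mathfrak{sl}_2$ of $\mathfrak{so}(W_\CC)$ are $h_t+h_N$ and $h_t-h_N$. Thus $\mathcal E_{\kappa,\mu}|_{D_W}$ splits holomorphically according to the eigenvalues $x$ of $h_N$, and the summand for $x$ is a sum of automorphic line bundles of weight $(\kappa+x,\kappa-x)$. The extreme eigenvalues are $x=\pm\mu_1$. For these, the two weights differ and one of them is negative. So any invariant section $s$ satisfies:
\begin{equation}\label{extreme}
\text{the components of $s(t)$ in the $(\pm\mu_1)$-eigenspaces of $h_N$ are zero.}
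\end{equation}

The same argument applies to $gW$ for each $g\in G(\QQ)$. Now $G(\QQ)$ is dense in $G(\RR)$, and $G(\RR)$ acts transitively on the pairs $(t,N)$, where $t\in D$ and $N$ is a real plane in $V^{1,1}_t$. By continuity, \eqref{extreme} holds for all such pairs. For fixed $t$, the vectors satisfying \eqref{extreme} for every $N$ form a proper $\mathrm{Spin}(m)$-invariant subspace of an irreducible representation. Hence $s(t)=0$.
\end{proof}

For a variation $\VV$ of weight $w$ with Hodge bundles $\mathcal V^{a,b}$, let
\[
K^p(\VV)=\bigl[\mathcal V^{p,w-p}\to\mathcal V^{p-1,w-p+1}\otimes\Omega^1\to\mathcal V^{p-2,w-p+2}\otimes\Omega^2\to\cdots\bigr]
\]
be the $p$-th graded piece of its de Rham complex, starting in degree $0$.

\begin{lem}\label{Kos}
Let $\VV$ be a homogeneous variation of weight $w$ on $S$. If $j\geq1$ and $2p\leq w+j$, then the cohomology sheaf $\mathcal H^j(K^p(\VV))$ has no nonzero global section.
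\end{lem}

\begin{proof}
We may assume $j\leq m$. After complexifying, we may work with one irreducible representation $H$ of $G_\CC$. Let $\mathfrak n\cong T_tD$ be the $(-1)$-eigenspace of $\mathrm{ad}\,h_t$. The sum of the complexes $K^p$ is a homogeneous complex of vector bundles. Its fiber at $t$ is the Chevalley--Eilenberg complex $H\otimes\bigwedge^\bullet\mathfrak n^\vee$. So the pullback of $\mathcal H^j(K^p)$ to $D$ is a direct sum of bundles $\mathcal E_{\kappa,\mu}$, where $(\kappa,\mu)$ occurs in the $\mathfrak l$-module $H^j(\mathfrak n,H)$.

The element $h_t$ acts on $H^{p-j,w-p+j}_t$ by $-e$, where
\[
e=\frac w2-p+j\geq\frac j2.
\]
Hence $\kappa=j-e\leq e$.

Use standard coordinates $\varepsilon_0,\varepsilon_1,\dots$ on a Cartan subalgebra of $\mathfrak l$, with $\varepsilon_0(h_t)=-1$ and $\varepsilon_i(h_t)=0$ for $i>0$. The roots of $\mathfrak n$ are then positive, and $\rho=(m/2,m/2-1,\dots)$. Let $\lambda=(\lambda_0,\lambda_1,\dots)$ be the highest weight of $H$. As $-e$ is an eigenvalue of $h_t$ on $H$, we have $e\leq\lambda_0$. By Kostant's theorem \cite[Theorem 5.14]{Ko}, the vector
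\[
(-\kappa,\mu)+\rho=\Bigl(\frac m2-\kappa,\ \mu_1+\frac m2-1,\ \dots\Bigr)
\]
is obtained from $\lambda+\rho$ by a signed permutation. The largest absolute value of its coordinates is therefore $\lambda_0+m/2$. This value is not attained by the first coordinate, because
\[
0\leq\frac{m-j}2\leq\frac m2+e-j<\frac m2+\lambda_0.
\]
Since $\mu$ is dominant, it is attained by the second. We obtain
\[
\mu_1=\lambda_0+1>e\geq\max(\kappa,0),
\]
and Lemma \ref{Hilb} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Key}]
We must show that $a$ has zero image in $H^0(B,R^q\pi_*\Omega^p_Y)$. This can be checked on a finite \'etale cover, so we assume that $\pi$ is of orthogonal type. Write $R^w=R^w\pi_*\QQ$.

For a polarizable variation $\VV$ on a smooth variety $M$ there is a map
\[
r:\Gr^p_FH^j(M,\VV_\CC)\to\mathbb H^j(M,K^p(\VV)).
\]
Indeed, the source is the hypercohomology of the graded logarithmic de Rham complex on a normal crossing compactification, and $r$ is restriction to $M$. It is compatible with morphisms of variations and with pullbacks.

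By Saito's theory \cite{Sa}, there is a decomposition $\pi_*\QQ_Y\cong\bigoplus_wR^w[-w]$ in the derived category of mixed Hodge modules on $B$. Taking cohomology gives an isomorphism of mixed Hodge structures
\begin{equation}\label{dec1}
H^{p+q}(Y,\QQ)\cong\bigoplus_jH^j(B,R^{p+q-j}).
\end{equation}
The graded de Rham functor commutes with proper direct images. So the same decomposition gives $R\pi_*\Omega^p_Y[-p]\cong\bigoplus_wK^p(R^w)[-w]$, and hence
\begin{equation}\label{dec2}
R^q\pi_*\Omega^p_Y\cong\bigoplus_j\mathcal H^j\bigl(K^p(R^{p+q-j})\bigr).
\end{equation}
These identifications are compatible with the maps $r$ on $Y$ and on $B$. To see this, extend $\pi$ to compactifications and apply the graded de Rham functor there.

As $a$ is pure, $a=r(\tilde a)$ for some $\tilde a\in\Gr^p_FW_{p+q}H^{p+q}(Y,\CC)$. Write $\tilde a=\sum\tilde a_j$ according to \eqref{dec1}. Condition \eqref{star} and the exactness of $\Gr_F^p$ show that $\tilde a_j$ is the image of a class
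\[
b_j\in\Gr^p_FH^j(S,\VV_\CC^{p+q-j}).
\]

Let $j\geq1$. Since $2p\leq p+q$, Lemma \ref{Kos} shows that $r(b_j)$ vanishes locally on $S$. Its pullback $r(\tilde a_j)$ then vanishes locally on $B$, so the $j$-th component of $a$ in \eqref{dec2} is zero.

Let $j=0$. By the Borel density theorem, the global sections of a homogeneous variation are $G$-invariant. They are thus killed by $h_t$, so their two Hodge indices agree. This gives $b_0=0$ if $q>p$. If $q=p$, then $\tilde a_0$ is a flat section whose value at a point is the restriction of $a$ to the fiber. It vanishes by assumption.
\end{proof}

\section{Polarized $K3$ surfaces}

\noindent We first pass from Proposition \ref{Key} to absolute classes. Suppose that $\pi:Y\to B$ has a model $Y_k\to B_k$ over $k$, and choose a smooth projective compactification $\overline Y_k$. Each $s\in B(\CC)$ gives a morphism of $k$-schemes $Y_s\to Y_k$. Pulling back and extending $\CC$-linearly, we get a ring homomorphism
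\[
s^*:H^q(Y,\Omega^p_Y)=\CC\otimes_kH^q(Y_k,\Omega^p_{Y_k/k})\to A^{p,q}(Y_s).
\]
The class $\overline{s^*a}$ is the usual restriction of $a$ to the fiber.

\begin{lem}\label{Abs}
Assume that $\pi$ is defined over $k$ and satisfies the hypothesis of Proposition \ref{Key}. For $s\in B(\CC)$, put
\[
C^p(Y_s)=s^*P^{p,p}(Y)\subset A^{p,p}(Y_s).
\]
\begin{enumerate}
\item[(i)] The map $a\mapsto\bar a$ identifies $C^p(Y_s)$ with the space of monodromy invariant classes in $H^{p,p}(Y_s)$.
\item[(ii)] For every $\alpha\in\CH^p(Y)$, we have $c(\alpha|_{Y_s})\in C^p(Y_s)$.
\end{enumerate}
\end{lem}

\begin{proof}
The morphism $Y_s\to Y_k$ factors through the inverse image of an affine open subset of $B_k$. Hence $s^*$ kills every class to which Proposition \ref{Key} applies. The case $q=p$ gives the injectivity in (i). Surjectivity is Deligne's global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{De}.

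For (ii), extend $\alpha$ to a cycle $\overline\alpha$ on $\overline Y$. It need not be defined over $k$. Its class lies in
\[
A^{p,p}(\overline Y)=\bigoplus_{i\geq0}\Omega^i_{\CC/k}\otimes_kH^p(\overline Y_k,\Omega^{p-i}_{\overline Y_k/k}),
\]
and restricts to $c(\alpha|_{Y_s})$. The summands with $i>0$ restrict to zero in $A^{p,p}(Y_s)$, by Proposition \ref{Key} in bidegree $(p-i,p)$. The summand with $i=0$ maps to $C^p(Y_s)$.
\end{proof}

We now construct the families, treating at the same time any polarized hyper-K\"ahler variety $(X,H)$ with $b_2\geq6$. Embed $X$ in $\mathbb P^N$ by the complete linear system of a multiple of $H$. In the Hilbert scheme of $\mathbb P^N$, let $B_0$ be the connected component through $X$ of the locus of smooth, nondegenerate, linearly normal deformations of $X$. It is defined over $k$. It is smooth, since deformations of $(X,H)$ are unobstructed. Let $\mathcal X\to B_0$ be the universal family. As $B_0$ maps to the moduli stack, every generically defined cycle on $X^n$ extends to the fiber power $\mathcal X^n$. The same holds for Hilbert schemes of points.

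Let $V=H^\perp\subset H^2(X,\QQ)$, with the Beauville--Bogomolov form. Its signature is $(2,b_2-3)$. We use the global Torelli theorem in the following form (\cite{Ve} and \cite[Sections 7 and 8]{Mar}; for $K3$ surfaces it is classical). The polarized monodromy group $\Gamma_0\subset\mathrm O(V)$ is arithmetic, and the period map embeds a connected component of the moduli space of marked polarized varieties as an open subset of $D$.

Choose a neat arithmetic group $\Gamma\subset G(\QQ)$ mapping into $\Gamma_0$. Let $B\to B_0$ be the corresponding connected finite \'etale cover. The period map $\varphi:B\to S$ is algebraic by Borel's theorem, and it is smooth. Denote its open image by $S^\circ$. By the Torelli theorem, the fibers of $\varphi$ are orbits $\mathrm{PGL}_{N+1}/I$, where $I$ is the finite group of automorphisms of $X$ acting trivially on $H^2$. These automorphisms extend to the universal deformation and act trivially on its base. Hence $B\to S^\circ$ is a locally trivial fibration in the analytic topology.

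Let $\pi:Y\to B$ be the pullback of $\mathcal X^n$ or, for $K3$ surfaces, of the relative Hilbert scheme. Put $\VV^w=\varphi_*R^w\pi_*\QQ$. This is a variation on $S^\circ$ with fiber $H^w(Y_s,\QQ)^I$.

\begin{lem}\label{Type}
If every $\VV^w$ extends to a homogeneous variation on $S$, then $\pi$ is of orthogonal type.
\end{lem}

\begin{proof}
The sheaf $R^b\varphi_*R^w\pi_*\QQ$ on $S^\circ$ is a variation of mixed Hodge structure with fiber
\[
H^b(\mathrm{PGL}_{N+1},\QQ)\otimes H^w(Y_s,\QQ)^I.
\]
The cohomology of $\mathrm{PGL}_{N+1}$ is generated by classes of degree $2i-1$ and weight $2i$. So for $b>0$ this variation has weights $>w+b$, and its $a$-th cohomology group has weights $>w+b+a$. The Leray spectral sequence of $\varphi$ now shows that
\[
W_{j+w}H^j(S^\circ,\VV^w)\to W_{j+w}H^j(B,R^w\pi_*\QQ)
\]
is surjective. The local cohomology $H^{j+1}_{S\setminus S^\circ}(S,\VV^w)$ has weights $>j+w$ by \cite{Sa}. Hence $W_{j+w}H^j(S,\VV^w)$ surjects onto the left-hand side, which proves \eqref{star}.
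\end{proof}

\begin{proof}[Proof of Theorem \ref{K3}]
For a $K3$ surface the group $I$ is trivial, and the cohomology is the sum of $V$ and three Tate structures. By the K\"unneth formula for $X^n$, and by \cite{dCM} for $X^{[n]}$, each $\VV^w$ is a sum of Tate twists of tensor products of symmetric powers of the standard variation $V$. It is therefore the restriction of a homogeneous variation. By Lemma \ref{Type}, we may apply Lemma \ref{Abs} to the family over $B_0$. Part (ii) places $c(z)$ in $C^p$, and part (i) shows that it is zero.
\end{proof}

\section{Polarized hyper-K\"ahler varieties}

\noindent We keep the notation of Section 3, with $Y_s=X^n$. In general the cohomology of $X$ is not built from $H^2$, and we use the Looijenga--Lunts--Verbitsky algebra instead. Recall from \cite{LL} and \cite[Section 2]{GKLR} that $\mathfrak{so}(H^2(X,\QQ))$ acts on $H^*(X,\QQ)$ by derivations of degree $0$, extending its action on $H^2$. This action is compatible with parallel transport, and the element $h_t$ given by the period of $X$ acts on $H^{a,b}(X)$ by $(a-b)/2$.

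The next lemma is essentially known (compare \cite{Ve} and \cite{BL}). We include a proof, since the extension across $S\setminus S^\circ$ is essential here: Lemma \ref{Hilb} does not allow poles.

\begin{lem}\label{Hom}
After replacing $\Gamma$ by a subgroup of finite index, each $\VV^w$ extends to a homogeneous variation on $S$.
\end{lem}

\begin{proof}
Let $D^\circ\subset D$ be the inverse image of $S^\circ$. We first show that the pullback of $\VV^w$ to $D^\circ$ is a constant local system. Let $t\in D$. By the surjectivity of the period map \cite{Hu}, $t$ is the period of a marked hyper-K\"ahler manifold in the same connected component as $X$. Its universal deformation gives a smooth proper marked family over a ball $O\subset D$ around $t$.

Outside a countable union of hypersurfaces, a point of $O$ lies in $D^\circ$ and has Picard number $1$. At such a point the marked manifold in the given component is determined by its period \cite[Theorem 2.2]{Mar}. So near this point the family over $O$ agrees with our marked polarized family. The identification is unique up to $I$, and hence is canonical on $I$-invariant cohomology. Every loop in $O\cap D^\circ$ can be moved off a countable union of hypersurfaces. It follows that $\VV^w$ has trivial monodromy on $O\cap D^\circ$. Thus the local system extends to $D$, which is simply connected, and it is constant.

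Let $E=H^w(X^n,\QQ)^I$ be its fiber and let $\tau:\Gamma\to\mathrm{GL}(E)$ be the monodromy of $\VV^w$. The action of $\mathfrak{so}(V)$ integrates to an algebraic representation $\sigma:G\to\mathrm{GL}(E)$. For $\gamma\in\Gamma$, both $\tau(\gamma)$ and $\sigma(\gamma)$ conjugate the action of $x\in\mathfrak{so}(V)$ to that of $\mathrm{Ad}(\gamma)x$. Hence
\[
u(\gamma)=\sigma(\gamma)^{-1}\tau(\gamma)
\]
commutes with $\sigma(G)$. In particular $u$ is a homomorphism, and $u(\gamma)$ preserves the Hodge decomposition.

Moreover, $\tau(\gamma)$ and $\sigma(\gamma)$ are induced by graded ring automorphisms of $H^*(X^n,\QQ)$ fixing the polarization. So they preserve the Hodge--Riemann form, and $u(\Gamma)$ lies in a compact group. On a subgroup of finite index, $\tau$ and $\sigma$ preserve a common lattice. Thus $u(\Gamma)$ is finite. On the kernel of $u$ we have $\tau=\sigma$, and the Hodge decomposition at $t\in D^\circ$ is given by $h_t$. This is the assertion.
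\end{proof}

\begin{proof}[Proof of Theorem \ref{HK}]
By Lemmas \ref{Hom} and \ref{Type}, Lemma \ref{Abs} applies to every fiber power of $\mathcal X\to B_0$. We obtain subrings
\[
C^*(X^r)\subset\bigoplus_pA^{p,p}(X^r),\qquad r\geq1.
\]
They contain the classes of generically defined cycles and inject into $H^*(X^r,\CC)$. They are stable under pullback and pushforward along projections, because pure classes are stable under these operations and $s^*$ commutes with them. In particular they are stable under composition of correspondences.

Put $Z=X^n$ and $d=\dim Z$. The K\"unneth projectors of $Z$ are monodromy invariant classes in $H^{d,d}(Z\times Z)$. By Lemma \ref{Abs}(i) they have unique lifts $\Pi^w\in C^d(Z\times Z)$. Let $\Delta\subset Z^2$ and $\delta\subset Z^3$ be the diagonal and the small diagonal. We claim that
\begin{gather}
\sum_w\Pi^w=c(\Delta),\qquad \Pi^w\circ\Pi^w=\Pi^w,\qquad\Pi^w\circ\Pi^{w'}=0\quad(w\neq w'),\label{proj}\\
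\Pi^{w''}\circ c(\delta)\circ(\Pi^w\otimes\Pi^{w'})=0\quad(w''\neq w+w').\label{mult}
\end{gather}
Indeed, all terms lie in $C^*(Z^2)$ or $C^*(Z^3)$, and the identities hold in ordinary cohomology.

Define
\[
A^{p,q}_{(i)}=\Pi^{p+q-i}_*A^{p,q}(Z).
\]
By \eqref{proj} these subspaces decompose $A^{p,q}(Z)$. By \eqref{graded}, the projector $\Pi^w$ acts on $\Gr^i_LA^{p,q}(Z)$ as the identity if $w=p+q-i$, and as zero otherwise. Since $L^\bullet$ is finite, this proves (i) and shows that $A^{p,q}_{(i)}=0$ for $i<0$. Property (ii) follows from \eqref{mult}, as $c(\delta)$ induces the product.

Let $z\in\CH^p(Z)$ be generically defined. For $w\neq2p$, the class $\Pi^w_*c(z)$ lies in $C^p(Z)$ and vanishes in ordinary cohomology, so it is zero. Hence $c(z)\in A^{p,p}_{(0)}$. For divisors, $H^1(Z,\mathcal O_Z)=0$ gives $L^1A^{1,1}(Z)=0$, so $A^{1,1}(Z)=A^{1,1}_{(0)}$. This proves (iii).

Finally, by (ii) and (iii), a polynomial $z$ in divisors and generically defined cycles has its class in the part with $i=0$. If $z$ is homologically trivial, this class also lies in $L^1$. By (i) we conclude that $c(z)=0$.
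\end{proof}

\end{document}
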